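\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BR}{\mathbb R}
\newcommand{\BS}{\mathbb S}
\newcommand{\BF}{\mathbb F}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calF}{\mathcal F}
\newcommand{\calM}{\mathcal M}
\newcommand{\calO}{\mathcal O}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Chain models and embeddings]{Chain models of configuration spaces give a complete obstruction to embedding in the metastable range}
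\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite $n$-dimensional complex. From the integral chain complexes of configuration spaces of at most $2r$ points in $K$ we define a class $v_r(K,m)$ that obstructs embedding $K$ in $\BR^m$. For $r=1$ it is the van Kampen obstruction. We prove that, for an $r$ depending only on $2n-m$, this single class is a complete obstruction in the whole metastable range. There is a parallel result for isotopy. Thus embeddability amounts to the solvability of one explicit system of linear equations over $\BZ$, of polynomial size.

Both results follow from a general theorem: in the stable range, a fibration has a section as soon as it has a chain-level section on a bounded number of Cartesian powers.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $K$ be a finite simplicial complex of dimension $n\geq1$, and let $F(K,k)\subset K^k$ be its space of $k$-tuples of distinct points. Chains on these spaces are much more accessible than their homotopy types. For a closed simply-connected manifold, Lambrechts and Stanley \cite{LS} used Lefschetz duality to model the rational cochains of $F(K,k)$ as a DG-module, and left open whether their model also gives the homotopy type. For smooth manifolds this was confirmed over $\BR$ by Idrissi \cite{Id1}, in parallel with work of Campos and Willwacher \cite{CW}. For integral homotopy invariance see \cite{Id2}. We do not settle that problem here.

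We study a question that lies behind it: \emph{when is a map between the integral chains of configuration spaces as good as a map between the spaces?} We answer it for the oldest application of these spaces, which is to embeddings in Euclidean space.

An embedding $K\hookrightarrow\BR^m$ induces a $\Sigma_2$-equivariant map $F(K,2)\to F(\BR^m,2)\simeq S^{m-1}$. Haefliger \cite{Ha} and Weber \cite{We} proved that in the metastable range $2m\geq3n+3$ the existence of such a map is also sufficient. When $m=2n\geq 6$, an equivariant augmentation-preserving \emph{chain} map is enough. This is the theorem of van Kampen, Shapiro and Wu \cite{vK,Sh,Wu}, which makes embeddability a problem of linear algebra. For $m<2n$ their class is only the first obstruction. The later ones have coefficients in the stable homotopy groups of spheres, and each is defined only when the previous ones vanish. Together they form a class in twisted stable cohomotopy; see \cite{Me}. We show that all of them can be replaced by one class in ordinary homological algebra.

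A \emph{matching} is a finite set $T$ with a free involution $t\mapsto\bar t$. Its orbits are its \emph{edges}. Put
\begin{equation}\label{E:FKT}
F(K,T):=\{x\in K^T: x_t\neq x_{\bar t}\text{ for all }t\in T\}.
\end{equation}
This is a contravariant functor on the category $\calM_r$ of matchings with at most $r$ edges and all equivariant maps. In Definition \ref{D:classes} we introduce a class
\[
v_r(K,m)\in\Ext^1_{\calM_r}\bigl(C_*F(K,-),\widetilde C_*F(\BR^m,-)\bigr).
\]
It vanishes exactly when there is an augmentation-preserving map
\[
C_*F(K,-)\to C_*F(\BR^m,-)
\]
in the derived category of diagrams. An embedding $f$ induces such a map, which we call $w_r(f)$.

\begin{thm}\label{T:main}
There are positive integers $r(e)$, with $r(e)=1$ for $e\leq0$, such that the following hold for every finite complex $K$ of dimension $n\geq 1$.
\begin{itemize}
\item[(i)] Let $2m\geq3n+3$ and $r\geq r(2n-m)$. Then $K$ has a PL embedding in $\BR^m$ if and only if $v_r(K,m)=0$.
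\item[(ii)] Let $2m\geq3n+4$ and $r\geq r(2n-m+1)$. Then two PL embeddings $f,g\colon K\to\BR^m$ are isotopic if and only if $w_r(f)=w_r(g)$.
\end{itemize}
The same statements hold for smooth embeddings of a closed smooth $n$-manifold.
\end{thm}

The main point is that $r$ does not depend on $K$. It depends only on the distance $2n-m$ from van Kampen's case. Hence, for fixed $n$ and $m$, embeddability is equivalent to an explicit linear system whose size is polynomial in the number of simplices (Corollary \ref{C:system}). The system involves no homotopy group of spheres, no Postnikov invariant and no product. Our proof does not estimate $r(e)$, but Proposition \ref{P:unbounded} shows that no bounded sequence will do.

A polynomial-time algorithm in this range was given earlier by \v Cadek, Kr\v c\'al and Vok\v r\'\i nek \cite{CKV}. It climbs an effectively constructed Moore--Postnikov tower. Arone and Krushkal \cite{AK} also use configurations of more than two points. Their obstructions refine the Haefliger--Weber condition outside the metastable range, whereas ours linearize it.

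The proof has three steps. First, a chain-level section of a fibration gives a class in a stage of the Goodwillie tower of $\Sigma^\infty\Omega^\infty$, evaluated on the spectrum of stable sections. This is a twisted form of the models of function spaces of Bendersky--Gitler \cite{BG} and Arone \cite{Ar}. Second, Brown--Comenetz duality maps every nonzero obstruction to one spectrum depending only on $2n-m$. This makes the bound uniform. Third, that spectrum is not connective, so the usual convergence estimates do not apply to it. However, its negative homotopy groups are finite, and the Eilenberg--Moore theorem for $p$-finite spaces supplies the convergence we need. This use of the Eilenberg--Moore theorem comes from $p$-adic homotopy theory \cite{Ma,DAG}. Kuhn and McCarty \cite{KM} studied the mod $2$ homology of the tower on nonconnective spectra, including Eilenberg--Mac\,Lane spectra.

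The paper is organized as follows. Section \ref{S:notation} fixes notation and states the results that we quote. Section \ref{S:classes} defines $v_r$ and $w_r$ and writes down the linear system. Section \ref{S:poly} shows that polynomial functors are determined by finite sets. Section \ref{S:tower} constructs the integers $r(e)$. Section \ref{S:sections} proves the theorem on sections of fibrations, and Section \ref{S:emb} applies it to embeddings. Section \ref{S:further} discusses the limits of the result.

\section{Notation}\label{S:notation}

We work in the $\infty$-categories of spaces, of spectra and of chain complexes. All limits, colimits and fibres are homotopy ones. We write $\BS$ for the sphere spectrum and identify the derived category $D(\BZ)$ with $H\BZ$-modules. For a space $Z$, $C_*Z$ is its integral chain complex and $\widetilde C_*Z$ is the fibre of the augmentation. For a spectrum $Y$ we put $C_*Y=H\BZ\wedge Y$. For $Q\in D(\BZ)$ we put $H^j(Q;\Lambda)=[Q,\Sigma^j\Lambda]$. A spectrum is \emph{$c$-connective} if its homotopy vanishes below degree $c$.

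For a space $B$, let $\calF_r(B)$ be the $\infty$-category of finite sets $S$ with $|S|\leq r$, equipped with a map $x\colon S\to B$. We allow $r=\infty$. The empty set is an initial object.

A cube is \emph{strongly cocartesian} if all its two-dimensional faces are pushouts. A covariant functor is \emph{$r$-excisive} if it takes strongly cocartesian $(r+1)$-cubes to cartesian cubes. It is then $s$-excisive for all $s\geq r$.

We use the following results.

\begin{itemize}
\item[(A)] (\cite{Go}, \cite[\S6.1.1]{HA}) Let $\calC$ have finite colimits and a terminal object. Every functor $\Phi\colon\calC\to D(\BZ)$ has a tower of universal $r$-excisive approximations $\Phi\to P_r\Phi$, which are equivalences on the terminal object. Their construction commutes with precomposition by a functor preserving pushouts and the terminal object.
\item[(B)] (\cite{Ar,AhK}) If $V$ is a $1$-connective spectrum, the connectivity of the map $C_*\Omega^\infty V\to P_r(C_*\Omega^\infty)(V)$ tends to infinity with $r$.
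\item[(C)] (\cite{Dw}, \cite[\S1.1]{DAG}) Call a space \emph{$p$-finite} if it has finitely many components, each with finitely many nontrivial homotopy groups, all of them finite $p$-groups. The functor $C^*(-;\BF_p)$ takes pullbacks of $p$-finite spaces to pushouts of $E_\infty$-$\BF_p$-algebras.
\item[(D)] (\cite{We,Ha}) Send an embedding $K\to\BR^m$ to the induced map $F(K,2)\to S^{m-1}$. The resulting function from isotopy classes of PL embeddings to equivariant homotopy classes is surjective if $2m\geq3n+3$ and bijective if $2m\geq3n+4$. The same holds for smooth embeddings of a closed smooth $n$-manifold.
\end{itemize}

\section{The classes $v_r$ and $w_r$}\label{S:classes}

For a space or poset $Z$ with an involution, let $Z(T)$ be the space or poset of equivariant maps $T\to Z$. It is a product of copies of $Z$, one for each edge of $T$. The morphisms of $\calM_r$ act by composites of permutations of factors, involutions on factors, projections and diagonals. For $Z=F(K,2)$ we recover \eqref{E:FKT}.

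We write $\Hom_{\calM_r}$, $\Ext_{\calM_r}$ and $\RHom_{\calM_r}$ for morphisms in the derived category of contravariant functors from $\calM_r$ to abelian groups. In that category there is a triangle
\[
\widetilde C_*F(\BR^m,-)\longrightarrow C_*F(\BR^m,-)\longrightarrow\BZ\stackrel{\partial}{\longrightarrow}\Sigma\widetilde C_*F(\BR^m,-),
\]
where $\BZ$ is the constant diagram.

\begin{defin}\label{D:classes}
The class $v_r(K,m)$ is the composite of the augmentation $C_*F(K,-)\to\BZ$ with $\partial$. For an embedding $f\colon K\to\BR^m$,
\[
w_r(f)\in\Hom_{\calM_r}\bigl(C_*F(K,-),C_*F(\BR^m,-)\bigr)
\]
is the map induced by $f$.
\end{defin}

By exactness, $v_r(K,m)=0$ if and only if the augmentation lifts to $C_*F(\BR^m,-)$. The map $w_r(f)$ is such a lift, and it depends only on the equivariant homotopy class of the map $F(K,2)\to S^{m-1}$ defined by $f$. For $r=1$ the $\Ext$ group is $H^m(F(K,2)/\Sigma_2;\widetilde H_{m-1}S^{m-1})$, with local coefficients. Up to sign, $v_1$ is then the Euler class of the associated sphere bundle, which is the van Kampen obstruction.

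We now make the lifting problem explicit. Let $D$ be the poset of ordered pairs of disjoint nonempty simplices of $K$. Its nerve has dimension at most $2n$ and is equivariantly homotopy equivalent to $F(K,2)$ \cite{Wu}. Let $O$ be the poset $\{\pm1,\dots,\pm m\}$ with $i<j$ if and only if $|i|<|j|$. Its nerve is the antipodal sphere $S^{m-1}$. Write $N_*$ for normalized chains on the nerve, and replace $\calM_r$ by a skeleton, which is a finite category.

For each string $\tau=(T_0\stackrel{\alpha_1}{\to}\cdots\stackrel{\alpha_q}{\to}T_q)$ in $\calM_r$ take an unknown homomorphism
\[
\phi_\tau\colon N_*D(T_q)\to N_{*+q}O(T_0).
\]
Let $d_j\tau$ be the string obtained by omitting $T_j$. Consider the equations
\begin{equation}\label{E:system}
\begin{gathered}
\partial\phi_\tau-(-1)^q\phi_\tau\partial
=\alpha_1^*\,\phi_{d_0\tau}+\sum_{0<j<q}(-1)^j\phi_{d_j\tau}+(-1)^q\phi_{d_q\tau}\,\alpha_q^*,\\
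\phi_{(\emptyset)}=\mathrm{id}_\BZ,
\end{gathered}
\end{equation}
where the right side of the first line is zero for $q=0$.

\begin{lemma}\label{L:system}
The class $v_r(K,m)$ vanishes if and only if \eqref{E:system} has an integral solution. If $K$ has $N$ simplices and $n,m,r$ are fixed, the system has $O(N^{2r})$ unknowns and equations, with bounded coefficients.
\end{lemma}

\begin{proof}
The complexes $N_*D(T)$ are free, so the bar resolution computes
\[
\RHom_{\calM_r}(N_*D(-),N_*O(-)).
\]
Up to a sign depending on $q$ in each $\phi_\tau$, the first line of \eqref{E:system} says that $\phi$ is a cycle of degree zero. Evaluation at $T=\emptyset$ identifies $\RHom_{\calM_r}(N_*D(-),\BZ)$ with $\BZ$. So the second line says that $\phi$ lifts the augmentation.

The nerve of $O(T_0)$ has dimension at most $r(m-1)$. Hence only boundedly many strings contribute. The poset $D(T_q)$ has at most $N^{2r}$ elements, and each is the top of boundedly many strict chains.
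\end{proof}

\section{Polynomial functors and finite sets of points}\label{S:poly}

Fix a space $B$ and a stable $\infty$-category $\calD$ with limits. Let $G$ be a contravariant functor from finite complexes over $B$ to $\calD$. We say that $G$ has \emph{degree at most $r$} if it takes strongly cocartesian $(r+1)$-cubes to cartesian cubes. The next lemma is the analogue for complexes of a basic fact of Weiss's manifold calculus \cite{Wei}, and it is proved by the same induction.

\begin{lemma}\label{L:poly}
If $G$ has degree at most $r$, then for every finite complex $A$ over $B$ the map
\[
G(A)\longrightarrow G'(A):=\lim_{S\in\calF_r(A)^{\op}}G(S)
\]
is an equivalence. The same holds with $\calF_\infty(A)$ in place of $\calF_r(A)$.
\end{lemma}

\begin{proof}
We first check that $G'$ has degree at most $r$. Write $A_y$ for the fibre of $A$ over $y\in B$. Then $G'(A)$ is the limit of $G$ on $\calF_r(B)^{\op}$, weighted by the presheaf
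\[
h_A(S,x)=\prod_{s\in S}A_{x(s)}.
\]
Weighted limits turn colimits of weights into limits. So it suffices to show that $A\mapsto h_A(S,x)$ takes strongly cocartesian $(r+1)$-cubes to cocartesian cubes.

Passing to a fibre preserves pushouts. Thus each factor is a strongly cocartesian cube, which we may represent by CW complexes $Z\cup\bigcup_{i\in I}Z_i$, for $I\subset\{0,\dots,r\}$, with $Z_i\cap Z_j=Z$ for $i\neq j$. A product of at most $r$ cells involves at most $r$ of the indices $i$. Hence the last vertex of the product cube is the union of the other vertices. These are subcomplexes, and they intersect as their index sets do. So the product cube is cocartesian.

The map $G\to G'$ is an equivalence on sets with at most $r$ elements, since $\calF_r(A)$ then has a terminal object. For a larger finite set, choose $r+1$ of its elements and form the cube obtained by deleting subsets of them. Induction on cardinality gives the result.

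Now let $A$ have dimension $t\geq1$. We induct on $t$, and then on the number of $t$-cells. Choose $r+1$ disjoint closed $t$-discs inside one $t$-cell. Deleting the interiors of subfamilies of these discs gives a strongly cocartesian cube. If $j\geq1$ discs are deleted, the result is equivalent to a complex in which that $t$-cell has been replaced by $j-1$ cells of dimension $t-1$. So $G\to G'$ is an equivalence at every vertex other than $A$, and therefore at $A$.

Finally, $G$ has degree at most $s$ for all $s\geq r$. Taking the limit over $s$ gives the last assertion.
\end{proof}

\section{The Goodwillie tower in negative degrees}\label{S:tower}

Let $\calC$ be the $\infty$-category of spectra $Y$ with a map $\pi\colon Y\to\BS$. Pushouts and pullbacks in $\calC$ are computed in spectra, so a square is a pushout if and only if it is a pullback. Let $\Sec(Y)$ be the space of sections of $\pi$, and put
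\[
\Phi(Y):=C_*\Sec(Y),\qquad\Phi_r:=P_r\Phi .
\]
The map $\pi$ induces an \emph{augmentation} $\epsilon\colon\Phi_r(Y)\to\Phi_r(\BS)=\BZ$. A section $s$ defines a class $[s]\in H_0\Phi_r(Y)$ of augmentation $1$.

Evaluation of sections is a natural map $\Phi(Y)\to C_*Y$. Its target is $1$-excisive, so for $r\geq1$ it factors through a natural map
\[
\beta\colon\Phi_r(Y)\to C_*Y,\qquad\text{with }C_*(\pi)\circ\beta=\epsilon .
\]
For a spectrum $W$ we have $\Sec(\BS\oplus W)=\Omega^\infty W$. By (A),
\[
\Phi_r(\BS\oplus W)=P_r(C_*\Omega^\infty)(W).
\]
We pull cohomology classes of $W$ back to $\Phi_r(\BS\oplus W)$ along $\beta$ and the projection to $W$.

\begin{lemma}\label{L:conv}
Let $W$ be a spectrum with finitely many nonzero homotopy groups, all of them finite $p$-groups. Then the map
\[
\colim_rH^*\bigl(\Phi_r(\BS\oplus W);\BZ/p^l\bigr)\longrightarrow H^*(\Omega^\infty W;\BZ/p^l)
\]
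is an isomorphism for every $l\geq1$.
\end{lemma}

\begin{proof}
By the five lemma we may take $l=1$. Choose $q$ so that $V=\Sigma^qW$ is $1$-connective, and put $Z=\Omega^\infty V$. For a finite complex $A$, let $V^A$ be the spectrum of unbased maps from $A$ to $V$. Put
\[
\calO_r(A):=\RHom\bigl(\Phi_r(\BS\oplus V^A),\BF_p\bigr),\qquad\calO(A):=\colim_r\calO_r(A).
\]
We claim that the natural map
\begin{equation}\label{E:compare}
\calO(A)\longrightarrow C^*(Z^A;\BF_p)
\end{equation}
is an equivalence. The lemma follows, because $W$ is a retract of $V^{S^q}\simeq V\oplus W$.

When $A$ is a finite set, the claim follows from (B). It is therefore enough to show that each side of \eqref{E:compare} is the colimit of its values on $\calF_\infty(A)$.

The functor $A\mapsto\BS\oplus V^A$ takes pushouts to pullbacks, which are also pushouts. So $\calO_r$, viewed as a contravariant functor to $D(\BZ)^{\op}$, has degree at most $r$. Lemma \ref{L:poly} gives $\calO_r(A)\simeq\colim_{\calF_\infty(A)}\calO_r(S)$. Taking the colimit over $r$ deals with the left side.

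The spaces $Z^A$ are $p$-finite. By (C), the functor $A\mapsto C^*(Z^A;\BF_p)$ to $E_\infty$-algebras preserves finite colimits. So it is the tensor $A\otimes C^*(Z;\BF_p)$, which preserves all colimits in $A$. Now $A\simeq\colim_{\calF_\infty(A)}S$. The indexing category has finite coproducts, so it is sifted, and sifted colimits of $E_\infty$-algebras are computed on underlying complexes. This deals with the right side.
\end{proof}

\begin{lemma}\label{L:die}
Let $W$ be a spectrum with finitely many nonzero homotopy groups, all finite and all in negative degrees. Every class $\lambda\in H^j(W;\BQ/\BZ)$ pulls back to zero on $\Phi_r(\BS\oplus W)$ for all large $r$.
\end{lemma}

\begin{proof}
The spectrum $W$ is a finite sum of primary parts, and $\lambda$ is a sum of classes pulled back from them. So we may assume that $W$ is $p$-primary. Then $H_j(W)$ is a finite $p$-group, and by universal coefficients $\lambda$ comes from a class $\lambda'\in H^j(W;\BZ/p^l)$ for some $l$.

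The space $\Omega^\infty W$ is contractible and the map $\Sigma^\infty_+\Omega^\infty W\to W$ is null. Hence $\lambda'$ restricts to zero on $\Omega^\infty W$. By Lemma \ref{L:conv} it vanishes at some finite stage of the tower, and so at all later stages.
\end{proof}

Let $I$ be the Brown--Comenetz dual of the sphere \cite{BC}. It is characterized by
\[
[X,I]=\Hom(\pi_0X,\BQ/\BZ).
\]
Thus $\pi_iI=0$ for $i>0$ and $\pi_0I=\BQ/\BZ$. For $i>0$ the group $\pi_{-i}I$ is dual to the $i$-th stable stem, so it is finite by Serre's theorem. For $e\geq0$ put $J_e=\tau_{\geq-e}I$ and $W_e=\tau_{<0}J_e$. With $H=H(\BQ/\BZ)$ we have a long fibre sequence
\begin{equation}\label{E:J}
\Sigma^{-1}W_e\stackrel{\kappa'}{\longrightarrow}H\stackrel{\iota}{\longrightarrow}J_e\longrightarrow W_e\stackrel{\kappa}{\longrightarrow}\Sigma H .
\end{equation}
Lemma \ref{L:die} applies to both $W_e$ and $\Sigma^{-1}W_e$.

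\begin{defin}\label{D:re}
For $e\geq 0$, let $r(e)$ be the least $r\geq1$ such that $\kappa'$ vanishes on $\Phi_r(\BS\oplus\Sigma^{-1}W_e)$ and $\kappa$ vanishes on $\Phi_r(\BS\oplus W_e)$. Since $W_0=0$ we have $r(0)=1$. For $e<0$ put $r(e)=1$.
\end{defin}

\begin{prop}\label{P:detect}
Let $Y\in\calC$, let $X$ be the fibre of $\pi\colon Y\to\BS$, and let $r\geq r(e)$.
\begin{itemize}
\item[(i)] If $\Sigma X$ is $(-e)$-connective and $H_0\Phi_r(Y)$ contains a class of augmentation $1$, then $\Sec(Y)$ is nonempty.
\item[(ii)] If $X$ is $(-e)$-connective, then $\pi_0\Sec(Y)\to H_0\Phi_r(Y)$ is injective.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $e\geq0$. Both parts use the following observation. Let $X'$ be $(-e)$-connective and let $0\neq\xi\in\pi_0X'$. Some character of $\pi_0X'$ is nonzero on $\xi$. It defines a map $X'\to I$, which lifts to $J_e$. So there is a map $X'\to J_e$ sending $\xi$ to a nonzero element $a\in\BQ/\BZ$.

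(i) Let $o\colon\BS\to\Sigma X$ be the connecting map. A section exists if and only if $o=0$. Suppose that $o\neq0$, and choose $\Sigma X\to J_e$ sending $o$ to $a\neq0$. Regard $a$ as a map $\BS\to H$.

The map $\iota\circ a\circ\pi$ factors through $o\circ\pi$, so it is null. By \eqref{E:J} there is a map $w\colon Y\to\Sigma^{-1}W_e$ with $\kappa'\circ w\simeq a\circ\pi$. The pair $(\pi,w)$ is a morphism $Y\to\BS\oplus\Sigma^{-1}W_e$ in $\calC$. By naturality of $\beta$, the pullback of $\kappa'$ along
\[
\Phi_r(Y)\longrightarrow\Phi_r(\BS\oplus\Sigma^{-1}W_e)
\]
is $a\cdot\epsilon$. It vanishes by Definition \ref{D:re}. Evaluating it on a class of augmentation $1$ gives $a=0$, a contradiction.

(ii) Let $s_0,s_1$ be sections that are not homotopic. Use $s_0$ to identify $Y$ with $\BS\oplus X$. Then $s_0$ corresponds to $0$ and $s_1$ to a nonzero $\xi\in\pi_0X$. By the observation and naturality, it suffices to show that $[a]\neq[0]$ in $H_0\Phi_r(\BS\oplus J_e)$ for every nonzero $a\in\BQ/\BZ$.

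Consider the commutative diagram
\[
\begin{array}{ccccc}
\Phi_r(\BS\oplus J_e)&\longrightarrow&\Phi_r(\BS\oplus W_e)&&\\
\downarrow&&\downarrow&&\\
C_*J_e&\longrightarrow&C_*W_e&\stackrel{\kappa}{\longrightarrow}&\Sigma H .
\end{array}
\]
The total composite has two null-homotopies. The first comes from the bottom row, by \eqref{E:J}. The second is pulled back from $\Phi_r(\BS\oplus W_e)$, by Definition \ref{D:re}. Their difference is a class $\psi\in H^0(\Phi_r(\BS\oplus J_e);\BQ/\BZ)$.

Restrict both null-homotopies to the space $\Omega^\infty J_e$. Since $\Omega^\infty W_e$ is contractible, we may regard each as a map from $\Omega^\infty J_e$ to the loop space of $\Omega^\infty\Sigma H$, which is the discrete group $\BQ/\BZ$. The second map is constant, because it factors through $\Omega^\infty W_e$. The first is an equivalence, because it exhibits $\Omega^\infty J_e$ as the fibre of $\Omega^\infty\kappa$. Hence $\psi([a])\neq\psi([0])$ for $a\neq0$.
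\end{proof}

\section{Chain-level sections of a fibration}\label{S:sections}

Let $E\to B$ be a fibration. For a space $A$ over $B$, write $\Gamma(A;E)$ for the space of lifts $A\to E$. For a finite set $x\colon S\to B$ this is the product of the fibres $E_{x(s)}$.

\begin{defin}
Put
\[
L_r(E):=\lim_{S\in\calF_r(B)^{\op}}C_*\Gamma(S;E).
\]
Evaluation at $S=\emptyset$ is an augmentation $L_r(E)\to\BZ$. A \emph{chain-level section of order $r$} is a class in $H_0L_r(E)$ of augmentation $1$.
\end{defin}

Restriction gives a map $C_*\Gamma(B;E)\to L_r(E)$. So every section $s$ of $E$ defines a chain-level section $[s]_r$.

\begin{thm}\label{T:sections}
Let $B$ be a finite complex of dimension at most $b$. Let $E\to B$ be a fibration with $(c-1)$-connected fibres, where $c\geq2$.
\begin{itemize}
\item[(i)] Let $b\leq2c-1$ and $r\geq r(b-c-1)$. If $E$ has a chain-level section of order $r$, then it has a section.
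\item[(ii)] Let $b\leq2c-2$ and $r\geq r(b-c)$. If two sections satisfy $[s_0]_r=[s_1]_r$, then they are homotopic through sections.
\end{itemize}
\end{thm}

\begin{proof}
We first stabilize, as in the theory of the stable cohomotopy Euler class \cite{KW}. For $y\in B$, the map from $E_y$ to a point makes $\Sigma^\infty_+E_y$ an object of $\calC$. For a finite complex $x\colon A\to B$ put
\[
Y(A):=\lim_{z\in A}\Sigma^\infty_+E_{x(z)},
\]
with the limit taken in $\calC$. Each point of $E_y$ defines a section of $\Sigma^\infty_+E_y\to\BS$. The resulting map $E_y\to\Sec(\Sigma^\infty_+E_y)$ becomes $E_y\to\Omega^\infty\Sigma^\infty E_y$ once a base point is chosen. It is $(2c-1)$-connected by Freudenthal's theorem. Taking limits gives natural maps
\[
\sigma_A\colon\Gamma(A;E)\longrightarrow\Sec(Y(A)).
\]
By obstruction theory, $\sigma_B$ is surjective on components if $b\leq2c-1$ and bijective on components if $b\leq2c-2$.

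The fibre of $\Sigma^\infty_+E_y\to\BS$ is $c$-connective. Induction on the cells of $B$ shows that the fibre $X$ of $Y(B)\to\BS$ is $(c-b)$-connective.

The functor $Y$ takes pushouts to pullbacks in $\calC$, and these are also pushouts. So $A\mapsto\Phi_r(Y(A))$ has degree at most $r$. Consider the commutative square
\[
\begin{array}{ccc}
C_*\Gamma(B;E)&\longrightarrow&\Phi_r(Y(B))\\
\downarrow&&\downarrow\\
L_r(E)&\longrightarrow&\displaystyle\lim_{S\in\calF_r(B)^{\op}}\Phi_r(Y(S)),
\end{array}
\]
whose horizontal maps are induced by $\sigma$. By Lemma \ref{L:poly}, its right vertical map is an equivalence. We obtain a map
\[
\theta\colon L_r(E)\longrightarrow\Phi_r(Y(B))
\]
with $\theta[s]_r=[\sigma_B(s)]$. Since $Y(\emptyset)=\BS$, it preserves augmentations.

In case (i), $\Sigma X$ is $(c-b+1)$-connective. Proposition \ref{P:detect}(i), with $e=b-c-1$, shows that $\Sec(Y(B))$ is nonempty. Hence so is $\Gamma(B;E)$.

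In case (ii), Proposition \ref{P:detect}(ii), with $e=b-c$, shows that $\sigma_B(s_0)$ and $\sigma_B(s_1)$ lie in the same component. Hence so do $s_0$ and $s_1$.
\end{proof}

\section{Obstructions to embedding and isotopy}\label{S:emb}

We can now prove the main theorem. Identify the poset $D$ of Section \ref{S:classes} with the realization of its nerve. Consider the sphere bundle
\[
E:=D\times_{\Sigma_2}S^{m-1}\longrightarrow B:=D/\Sigma_2 .
\]
Its sections are the equivariant maps $D\to S^{m-1}$.

\begin{lemma}\label{L:identify}
There is an equivalence
\[
\RHom_{\calM_r}\bigl(C_*F(K,-),C_*F(\BR^m,-)\bigr)\simeq L_r(E).
\]
It identifies lifts of the augmentation with chain-level sections of order $r$. It sends $w_r(f)$ to $[s_f]_r$, where $s_f$ is the section defined by $f$.
\end{lemma}

\begin{proof}
Replace $F(K,T)$ by $D(T)$ and $F(\BR^m,T)$ by $S^{m-1}(T)$. The presheaf of spaces $D(-)$ is the colimit of the representable presheaves mapping to it, and $C_*$ preserves colimits. By the Yoneda lemma, the left side is therefore the limit of $C_*S^{m-1}(T)$ over the $\infty$-category of equivariant maps $T\to D$ with $T\in\calM_r$.

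The involution on $D$ is free. So taking homotopy orbits identifies $\Sigma_2$-spaces over $D$ with spaces over $B$. Matchings with at most $r$ edges correspond to sets with at most $r$ elements, and $S^{m-1}(T)=\Gamma(T/\Sigma_2;E)$. The limit is thus $L_r(E)$.

On both sides the augmentation is evaluation at the empty set. On both sides the class of an equivariant map $D\to S^{m-1}$ is obtained by composing it with the maps $T\to D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
Necessity in both parts was noted after Definition \ref{D:classes}. For sufficiency we apply Theorem \ref{T:sections} with $b=2n$ and $c=m-1$. Note that $c\geq2$ and $b-c-1=2n-m$.

In (i) we have $b\leq2m-3=2c-1$. If $v_r(K,m)=0$, Lemma \ref{L:identify} gives a chain-level section of order $r$. So $E$ has a section, that is, there is an equivariant map $F(K,2)\to S^{m-1}$. By (D), $K$ embeds in $\BR^m$.

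In (ii) we have $b\leq2m-4=2c-2$. If $w_r(f)=w_r(g)$, then $[s_f]_r=[s_g]_r$. So $s_f$ and $s_g$ are homotopic, and by (D) the embeddings are isotopic.

For a closed smooth manifold, choose a triangulation and use the smooth case of (D).
\end{proof}

Combining the theorem with Lemma \ref{L:system} gives the following.

\begin{cor}\label{C:system}
Fix $n\geq1$ and $m$ with $2m\geq3n+3$, and put $r=r(2n-m)$. An $n$-complex with $N$ simplices has a PL embedding in $\BR^m$ if and only if the linear system \eqref{E:system}, which has $O(N^{2r})$ unknowns and equations, has a solution in integers.\qed
\end{cor}

\section{The number of points and the role of the diagonals}\label{S:further}

We end by showing that two features of the theorem are necessary. The first is that the number of points grows with $2n-m$.

\begin{prop}\label{P:unbounded}
For every $r\geq 1$ there are $n$ and $m$ with $2m\geq3n+4$, and two PL embeddings $f,g\colon S^n\sqcup S^n\to\BR^m$, such that $w_r(f)=w_r(g)$ but $f$ and $g$ are not isotopic. In particular the integers $r(e)$ are unbounded.
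\end{prop}

\begin{proof}
Choose an odd prime $p>r$. The element $\beta_1$ of the stable stem $u=2p^2-2p-2$ satisfies $\beta_1^r\neq0$ \cite{To}. Take $n\geq2ru+2$ and $m=2n+1-ru$, so that $2m\geq 3n+4$. Represent $\beta_1^r$ by a composite of based maps
\[
\gamma\colon S^{2n}=Z_0\to Z_1\to\cdots\to Z_r=S^{m-1},\qquad Z_j=S^{2n-ju}.
\]

For a based space $Z$ put
\[
D_Z:=F(S^n,2)\sqcup F(S^n,2)\sqcup(\Sigma_2\times Z).
\]
Then $F(S^n\sqcup S^n,2)=D_{S^n\times S^n}$. Fix an equivariant map $D_{S^{m-1}}\to S^{m-1}$ that is the identity on $\{1\}\times S^{m-1}$. Precompose it with the map induced by the collapse $S^n\times S^n\to S^{2n}$ followed either by $\gamma$ or by the constant map. The collapse splits stably, so the two resulting equivariant maps are not homotopic. By (D) they come from embeddings $f$ and $g$ that are not isotopic.

It remains to show that $\gamma$ and the constant map induce the same morphism $C_*D_{Z_0}(-)\to C_*D_{Z_r}(-)$ in the derived category. We use free simplicial abelian groups on singular complexes. The base point gives natural splittings
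\[
\BZ[D_Z(T)]=\BZ[D_*(T)]\oplus R_Z(T),\qquad
\BZ[D_Z]=\BZ[D_*]\oplus\bigl(\BZ[\Sigma_2]\otimes\widetilde\BZ[Z]\bigr).
\]
We must show that $\gamma$ induces zero on $R$.

The group $\BZ[D_Z(T)]$ is a tensor power of $\BZ[D_Z]$. Let $R^l_Z(T)$ be spanned by the tensors with at least $l$ factors in $\BZ[\Sigma_2]\otimes\widetilde\BZ[Z]$. Then $R^1_Z=R_Z$ and $R_Z^{r+1}=0$. The diagonal sends $\bar z=z-*$ to $\bar z\otimes*+*\otimes\bar z+\bar z\otimes\bar z$, and the augmentation kills $\bar z$. So the $R^l_Z$ are subdiagrams. Moreover, the diagram $R^l_Z/R^{l+1}_Z$ is obtained by applying levelwise to $\widetilde\BZ[Z]$ a functor of abelian groups, and for $l\geq 1$ this functor vanishes at $0$.

Each map $\widetilde\BZ[Z_j]\to\widetilde\BZ[Z_{j+1}]$ is simplicially null-homotopic, since the spheres have different dimensions. Levelwise functors preserve simplicial homotopies \cite{Do}. Hence each map induces zero on all the quotients $R^l/R^{l+1}$ with $l\geq 1$. In the derived category, $R^l_{Z_j}\to R^l_{Z_{j+1}}$ therefore factors through $R^{l+1}_{Z_{j+1}}$. The composite of the $r$ maps factors through $R^{r+1}_{Z_r}=0$.
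\end{proof}

The second feature is the use of non-injective maps of matchings.

\begin{rmk}
Suppose that we kept only the injective maps in $\calM_r$. The tensor powers of a solution for $r=1$ would then be a solution for every $r$, and we would see nothing beyond van Kampen's class. All the higher obstructions are thus carried by compatibility with the diagonal maps.

This relates our result to \cite{LS}. For a closed manifold $M$, the space $F(M,T)$ is the complement of a transverse system of diagonals, and the total cofibres of that paper model the cochains on such complements as modules. Restriction along diagonal maps is what produces the cup product, and it is the structure that a module model omits. Theorem \ref{T:main} shows that, for embeddings in the metastable range, a bounded part of this structure suffices, and that it can be imposed by linear equations.
\end{rmk}

\end{document}
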